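# On the continuum limit of the asymmetric exclusion process on road networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The asymmetric exclusion process is the basic stochastic model of vehicles or molecular motors moving along a track. On a single road, its large-scale behavior is given by the Lighthill–Whitham–Richards (LWR) conservation law. On a network, it is customary to keep this law on every road and to couple the roads by a mean-field rule. Whether a continuum limit exists when three or more roads meet has remained an open question.

We prove that it does, on every finite network and for every initial density profile. A junction may have any number of roads, any finite internal layout, sources and sinks, and periodic on-and-off signals. The limit is the unique LWR solution obeying a demand–supply rule at each junction, and this rule is the limit of the stationary currents of a finite Markov chain. The proof combines the Lax–Hopf formula for cumulative counts with a coupling estimate that is uniform in the size of that chain. As an application, we compute the rule exactly for symmetric merges and diverges.

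## 1. Introduction

Exclusion processes describe transport by carriers that cannot overlap. They are widely used for road traffic and intracellular transport (Chowdhury et al., 2000), where tracks form networks and throughput is decided at the junctions. On a single road, the rescaled density converges to the entropy solution of the LWR equation (Rezakhanlou, 1991; Seppäläinen, 1999; Bahadoran et al., 2006). For networks, predictions rest on mean-field or heuristic hydrodynamic arguments supported by simulation (Pronina and Kolomeisky, 2005; Embley et al., 2009; Neri et al., 2011; Zhang et al., 2019).

The closest rigorous results concern one or two roads. Liggett (1975) and Bahadoran (2012) treated reservoirs, Seppäläinen (2001) a slow bond, and Bahadoran (2004) a general local blockage on a line. More is known for deterministic models. Andreianov et al. (2017) identified the vanishing viscosity limit at a junction. Galise et al. (2015) and Cardaliaguet et al. (2024) homogenized traffic lights on two and three roads, respectively. Ancona et al. (2026) studied follow-the-leader limits at a two-road interface.

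To the best of our knowledge, no hydrodynamic limit has been proved for asymmetric exclusion at a general junction. There are three obstacles.

- With three or more roads, no single cumulative count covers the network. The variational and subadditive arguments used on a line therefore do not determine the junction flows.
- The invariant measures are not explicit, even for one slow bond.
- Compactness yields a junction condition along each subsequence, but different subsequences could yield different conditions.

The findings of this paper are as follows.

**1(a).** At an arbitrary junction, the process has a deterministic continuum limit. Its junction condition is independent of the initial data and of any subsequence (Theorem 4.4).

**1(b).** The same holds on every finite network, with no restriction on spillback (Corollary 4.5).

**2.** The stationary currents of a junction fed by distant reservoirs converge. Their limit depends only on demands and supplies, and it is the junction rule of the continuum model (Theorem 5.1).

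**3.** For a symmetric merge, the rule is the equal-priority merge of Daganzo (1995). This confirms the currents predicted in the physics literature (Theorem 6.1).

Following the analysis of on-and-off signals by Han et al. (2014), we work with cumulative counts. The count on a road obeys the Lax–Hopf formula without knowledge of the actual junction flow, and this formula is stable under uniform convergence. Strict concavity of the fundamental diagram, which also plays a role in their analysis, turns such weak convergence into strong convergence. Here the switching is random and is caused by the particles themselves.

We also use the couplings of Liggett (1976) and Rezakhanlou (1991), and the $L^1$-dissipative germs of Andreianov et al. (2011). The main new step is Lemma 4.3, which removes the third obstacle.

Section 2 defines the two models. Section 3 treats the interior of a road, and Section 4 proves convergence. Section 5 identifies the junction rule, Section 6 applies it, and Section 7 concludes.

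## 2. The exclusion process at a signalized junction

### 2.1. The microscopic model

A junction consists of a finite, possibly empty, set of sites $K$ and $d\ge1$ roads. Road $l$ has sites $(l,x)$, $x=1,2,\dots$, numbered away from the junction. Bond $x$ joins sites $x$ and $x+1$. Put $\bar K=K\cup\{(l,1):1\le l\le d\}$.

A configuration $\eta$ assigns 0 or 1 to each site. It evolves through independent Poisson clocks of three kinds.

- On each bond of road $l$, outward jumps have rate $p_l\ge0$ and inward jumps have rate $q_l\ge0$. We assume $b_l:=p_l-q_l\neq0$. The road is outgoing if $b_l>0$ and incoming if $b_l<0$.
- For $y,z\in\bar K$, jumps from $y$ to $z$ have rate $a(y,z,t)$.
- At $y\in\bar K$, births and deaths have rates $a^\pm(y,t)$.

A jump is carried out only if its origin is occupied and its target is empty. A birth sets the site to 1, and a death sets it to 0. The only assumption on the junction is the following.

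**(J)** The nonnegative rates $a$ and $a^\pm$ are bounded, measurable and periodic in $t$, with a common period that we normalize to 1.

A red light is thus a time interval on which some rates vanish.

Let $\Lambda=\max_l(p_l+q_l)$. The instantaneous outward current on bond $x$ of road $l$ and the fundamental diagram are
$$
j_{l,x}(\eta)=p_l\eta(x)(1-\eta(x+1))-q_l\eta(x+1)(1-\eta(x)),\qquad f_l(r)=b_l\,r(1-r).
$$
We omit the road index when it is clear. The current is nondecreasing in $\eta(x)$ and nonincreasing in $\eta(x+1)$. Its mean under the Bernoulli product measure of density $r$ is $f_l(r)$.

### 2.2. The open junction and the continuum model

Fix $k\in[0,1]^d$ and $L\ge2$. The *open junction* keeps only $K$ and the road sites with $x\le L$. Whenever a clock of bond $L$ rings, site $(l,L+1)$ first receives the value $\mathbf 1_{\{U<k_l\}}$, where $U$ is a fresh uniform variable. The jump is then attempted. We call this a reservoir of density $k_l$. It amounts to births at rate $q_lk_l$ and deaths at rate $p_l(1-k_l)$ at site $(l,L)$.

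This finite Markov chain has a time-periodic law. Under that law, set
$$
\gamma^L_l(k)=\int_0^1E\,j_{l,x}\,dt .
$$
Conservation of particles makes this independent of $x\in\{1,\dots,L\}$. Lemma 4.1 will show that it is also independent of the periodic law chosen. Define
$$
\Delta(k)=\limsup_{L\to\infty}\sum_l\big|\gamma^L_l(k)-f_l(k_l)\big|,\qquad \mathcal G=\{k:\Delta(k)=0\}. \tag{1}
$$

**Definition 2.1.** A *$\mathcal G$-solution* is a family $\rho_l\in C([0,\infty);L^1_{loc}[0,\infty))$ with values in $[0,1]$ and the following properties. Each $\rho_l$ is a Kruzhkov entropy solution of
$$
\partial_t\rho_l+\partial_xf_l(\rho_l)=0,\qquad t>0,\ x>0, \tag{2}
$$
and the vector of traces $u(t)=(\rho_l(t,0+))_l$ belongs to $\mathcal G$ for almost every $t$.

We write $g_l$ for the Godunov flux. Thus $g_l(r,k)=\min_{[r,k]}f_l$ if $r\le k$, and $g_l(r,k)=\max_{[k,r]}f_l$ otherwise. It is nondecreasing in $r$.

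Besides the classical theory of scalar conservation laws, we use four published results. In (R1), (R2) and (R4), the jump rates are $p_l,q_l$ throughout.

**(R1)** (Bahadoran et al., 2006.) Consider initial configurations on $\mathbb Z$, supported in $[-Cn,Cn]$, whose rescaled empirical measures converge weakly to $r^0dx$. Then the rescaled empirical measure at time $nt$ converges in probability to $r(t,\cdot)dx$, where $r$ is the entropy solution on the line with flux $f_l$ and datum $r^0$.

**(R2)** (Liggett, 1976; 1985, Section VIII.3.) Consider two copies on $\mathbb Z$ driven by the same clocks. Every translation-invariant stationary law of the pair is concentrated on pairs with $\eta\le\beta$ or $\eta\ge\beta$. Each marginal is a mixture of Bernoulli product measures.

**(R3)** (Vasseur, 2001.) A bounded entropy solution of (2) has a strong trace: $\operatorname{ess\,lim}_{x\downarrow0}\int_0^T|\rho_l(t,x)-u_l(t)|\,dt=0$ for every $T$.

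**(R4)** (Liggett, 1975; Bahadoran, 2012.) On a segment with reservoirs of density $r$ on the left and $k$ on the right, the stationary current tends to $g_l(r,k)$ as the length tends to infinity.

## 3. Cumulative counts and the Lax–Hopf formula

Let $J_l(t)$ be the net number of outward crossings of bond 1 of road $l$ up to time $t$. The cumulative count is
$$
H_l(t,x)=J_l(t)-\sum_{y=2}^x\eta_t(l,y),\qquad x\ge1 .
$$
It changes by $\pm1$ exactly when a particle crosses bond $x$. Set $H_l(t,0)=H_l(t,1)$ and interpolate linearly in $x$. For a sequence of processes $\eta^n$, define
$$
N^n_l(t,x)=n^{-1}H_l(nt,nx).
$$
Convergence of counts always means locally uniform convergence. We say that $\eta^n$ has *initial profile* $\rho^0$ if $N^n_l(0,x)\to-\int_0^x\rho^0_l$ in probability for all $l$ and $x$.

### 3.1. The dynamics inside a road

**Lemma 3.1.** *For arbitrary initial laws, $(N^n)$ is tight. Almost surely, every limit point $N$ is Lipschitz and satisfies, for $0\le s<t$ and $x>2\Lambda(t-s)$,*
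$$
N_l(t,x)=\min_{|v|\le|b_l|}\Big\{N_l\big(s,x-v(t-s)\big)+(t-s)\frac{(b_l-v)^2}{4b_l}\Big\} \tag{3}
$$
*if $b_l>0$. If $b_l<0$, the same formula holds with a maximum. Consequently, $\rho_l=-\partial_xN_l$ is an entropy solution of (2), it is continuous in time with values in $L^1_{loc}$, and $\partial_tN_l=f_l(\rho_l)$.*

*Proof.* The function $N^n_l$ is 1-Lipschitz in $x$. Its time increments at a bond are bounded by $1/n$ times the number of rings on that bond, and these rings have rate at most $\Lambda$. The law of large numbers gives tightness and Lipschitz limits.

Fix $s,t,x$ as in the statement. At time $ns$, restrict the configuration to the interval with center $nx$ and radius $2\Lambda n(t-s)$, and extend it by zero to $\mathbb Z$. Run this copy with the same clocks inside the interval. Disagreement enters from each end no faster than a Poisson process of rate $\Lambda$. With probability tending to one, the two processes therefore have the same current at $nx$ up to time $nt$.

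Suppose that the configurations at time $ns$ are deterministic and that their rescaled counts converge on this interval, up to additive constants. By (R1) and the Lax–Hopf formula on the line, the two sides of (3), evaluated on $N^n$, differ by $o(1)$ in probability. Here we use that the right side is 1-Lipschitz in $N_l(s,\cdot)$ for the uniform norm.

By the Arzelà–Ascoli theorem, every sequence of configurations has a subsequence of this kind. The error is therefore $o(1)$ uniformly over the configuration at time $ns$. The Markov property gives (3) almost surely for rational $s,t,x$, and continuity gives it for all values.

Near each point with $x>0$, the function $N_l$ thus coincides with a Lax–Hopf solution on the line. The remaining assertions follow from this and from $0\le\rho_l\le1$. ∎

### 3.2. From weak to strong convergence

Fix $0\le s<t$ and $w>0$, and put
$$
T_0=\lceil ns\rceil,\qquad T_1=\lfloor nt\rfloor,\qquad M=\lfloor nw\rfloor .
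$$
Let $\langle\cdot\rangle_n$ denote the average over times in $[T_0,T_1]$ and sites in $\{1,\dots,M\}$. Let $\langle\cdot\rangle$ denote the average over $[s,t]\times[0,w]$.

**Lemma 3.2.** *Suppose $N^n\to N$ in law. Let $\beta^n$ be a second exclusion process on road $l$, started at time $T_0$ independently of the later clocks. Assume that it shares the clocks of bonds $1,\dots,M$ with $\eta^n$, and that its law is Bernoulli with density $k_l$ at all times. Then*
$$
\limsup_n\big\langle P(\eta^n\ne\beta^n)\big\rangle_n\le\big\langle E(\rho_l-k_l)^2\big\rangle^{1/2}. \tag{4}
$$

*Proof.* Consider the law of the pair seen from a uniformly chosen time and site of the averaging box, extended arbitrarily outside the box. Let $\mu$ be a limit point of these laws along a subsequence that realizes the limit superior.

The measure $\mu$ is translation invariant. By Dynkin's formula, the box average of the expected generator of any local function is $O(1/n)$. Hence $\mu$ is stationary for the coupled process on $\mathbb Z$.

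By (R2), under $\mu$ the configuration $\eta$ is Bernoulli with a random density $R$, and it is ordered with respect to $\beta$. The density of $\beta$ is $k_l$. The spatial ergodic theorem gives
$$
\mu\big(\eta(0)\ne\beta(0)\big)=E|R-k_l| .
$$

The box averages of $E\eta$ and $Ej(\eta)$ are averages of the space and time increments of $EH_l$. These increments, divided by $n$, are uniformly integrable because they are dominated by Poisson counts or by constants. Lemma 3.1 therefore gives
$$
ER=\langle E\rho_l\rangle,\qquad Ef_l(R)=\langle E\,\partial_tN_l\rangle=\langle Ef_l(\rho_l)\rangle .
$$
Since $f_l$ is quadratic and $b_l\ne0$, we obtain $E(R-k_l)^2=\langle E(\rho_l-k_l)^2\rangle$. The Cauchy–Schwarz inequality yields (4). ∎

**Remark 3.3.** The curvature of $f_l$ is what makes closeness of counts imply closeness site by site. It plays the role of the Oleinik estimate in Han et al. (2014).

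## 4. Convergence results

### 4.1. Comparison of two processes

For configurations $\eta$ and $\zeta$, define on each bond
$$
Q^+=j(\eta\vee\zeta)-j(\zeta),\qquad Q^-=j(\eta\vee\zeta)-j(\eta),\qquad Q=Q^++Q^- .
$$
Then $|Q|\le2\Lambda$, and the monotonicity of $j$ gives
$$
Q^+-Q^-=j(\eta)-j(\zeta),\qquad Q^\pm_{l,x}\ge-\Lambda\big(\eta(x+1)-\zeta(x+1)\big)^\pm . \tag{5}
$$

Let $\varphi\ge0$ be a finitely supported weight that is constant on $\bar K$. If two processes share all clocks that affect the support of $\varphi$, then
$$
\Big[E\sum_y\varphi(y)\big(\eta_\tau(y)-\zeta_\tau(y)\big)^\pm\Big]_{\tau=T_0}^{\tau=T_1}
\le\int_{T_0}^{T_1}\sum_{l,x}\big(\varphi(l,x+1)-\varphi(l,x)\big)\,EQ^\pm_{l,x}\,d\tau . \tag{6}
$$

To verify this standard inequality, note that the map $S$ performing a jump attempt preserves order. Hence $(S\eta-S\zeta)^+\le S(\eta\vee\zeta)-S\zeta$, while $(\eta-\zeta)^+=\eta\vee\zeta-\zeta$. Jumps inside $\bar K$ therefore cannot increase the weighted sum, and jumps on road bonds contribute at most the right side of (6). Births and deaths only erase discrepancies. The other sign is symmetric.

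The same argument applies at reservoirs that share the variables $U$. There we set $\varphi(l,L+1)=0$ and include $U$ in the expectation.

**Lemma 4.1.** *For any $k,k'\in[0,1]^d$ and any periodic laws of the two open junctions,*
$$
\sum_l|\gamma_l^L(k)-\gamma_l^L(k')|\le2\Lambda\sum_l|k_l-k'_l|, \tag{7}
$$
$$
\sum_l\operatorname{sgn}(k_l-k'_l)\big(\gamma_l^L(k)-\gamma_l^L(k')\big)\le0 . \tag{8}
$$

*Proof.* Drive both chains with the same clocks and uniform variables. Start from the product of the two laws and take a Cesàro limit over integer times. This gives a periodic joint law with the prescribed marginals.

Let $A_l^\pm=\int_0^1EQ^\pm_{l,L}\,d\tau$. Inequality (6), with $\varphi=1$ on all retained sites, and (5) give
$$
\sum_lA_l^\pm\le0,\qquad A_l^\pm\ge-\Lambda(k_l-k_l')^\pm,\qquad A_l^+-A_l^-=\gamma_l^L(k)-\gamma_l^L(k').
$$
Thus $\sum_l|A_l^\pm|\le2\Lambda\sum_l(k_l-k_l')^\pm$, which proves (7).

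If $k_l\ge k_l'$ then $A_l^-\ge0$, and if $k_l\le k_l'$ then $A_l^+\ge0$. In every case, the $l$-th term of (8) is at most $A_l^++A_l^-$. Summing over $l$ proves (8). ∎

By (7), $\gamma^L$ is well defined and $\Delta$ is Lipschitz. Write $\Phi_l(r,r')=\operatorname{sgn}(r-r')(f_l(r)-f_l(r'))$. Letting $L\to\infty$ in (8) gives
$$
\sum_l\Phi_l(k_l,k'_l)\le0\qquad\text{for all }k,k'\in\mathcal G . \tag{9}
$$

**Lemma 4.2.** *Any two $\mathcal G$-solutions satisfy, for all $X,t>0$,*
$$
\sum_l\int_0^X|\rho_l-\rho'_l|(t,x)\,dx\le\sum_l\int_0^{X+\Lambda t}|\rho_l-\rho'_l|(0,x)\,dx .
$$

*Proof.* Kruzhkov's inequality on road $l$, together with (R3), gives the estimate for that road with the additional term $\int_0^t\Phi_l(u_l,u_l')\,d\tau$ on the right. By (9), these terms have a nonpositive sum. ∎

### 4.2. Convergence at a single junction

The next lemma shows that if the density stays near $k$ in a long thin box beside the junction, then $k$ nearly belongs to $\mathcal G$. Its hypothesis concerns one sequence of scales, whereas its conclusion concerns all large $L$.

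**Lemma 4.3.** *Suppose $N^n\to N$ in law along a subsequence. For every $k\in[0,1]^d$, $0\le s<t$ and $w>0$,*
$$
\Delta(k)\le\frac{d\,w}{t-s}+8\Lambda\sum_l\big\langle E(\rho_l-k_l)^2\big\rangle^{1/2}. \tag{10}
$$

*Proof.* **Part 1.** We introduce two auxiliary processes. Choose $L=L_n\ge M+2$ so that $\sum_l|\gamma^L_l(k)-f_l(k_l)|\to\Delta(k)$. No upper bound on $L/n$ is imposed.

Let $\zeta$ be the open junction of size $L$ with densities $k$. Let $\beta$ consist of $d$ disconnected roads with sites $1,\dots,L$. Road $l$ of $\beta$ shares its clocks and its outer reservoir with $\zeta$. At its inner end it has an independent reservoir, also of density $k_l$.

The Bernoulli product measure with densities $k_l$ is stationary for $\beta$. By Cesàro averaging, the pair $(\zeta,\beta)$ has a periodic law with this $\beta$-marginal. Start the pair from that law at time $T_0$, independently of the past of $\eta=\eta^n$. Use the clocks of $\eta$ inside $\bar K$ and on bonds $1,\dots,M$, and independent clocks on the other bonds.

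**Part 2.** We bound the flux of discrepancies between $\beta$ and $\zeta$ from below. Fix a road $l$ and $1\le x<L$. Apply (6) over one period, with $\varphi$ the indicator of sites $x+1,\dots,L$ on that road. The left side vanishes, so
$$
\int_0^1EQ^\pm_{l,x}(\beta,\zeta)\,d\tau\ \ge\ \int_0^1EQ^\pm_{l,L}(\beta,\zeta)\,d\tau\ \ge\ 0 .
$$
The last inequality follows from (5), because the outer reservoir takes the same value in both processes. By (5) again, the two nonnegative integrals on the left differ by $f_l(k_l)-\gamma_l^L(k)$. Their sum therefore satisfies
$$
\int_0^1EQ_{l,x}(\beta,\zeta)\,d\tau\ \ge\ \big|\gamma^L_l(k)-f_l(k_l)\big| . \tag{11}
$$

**Part 3.** We bound the flux of discrepancies between $\eta$ and $\zeta$ from above. Apply (6) with $\varphi=1$ on $K$ and $\varphi(l,x)=(1-(x-1)/M)^+$, and add the inequalities for the two signs. The weight has total mass at most $|K|+dM$ and drops by $1/M$ across each of the bonds $1,\dots,M$. Hence
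$$
\sum_l\big\langle EQ_{l,x}(\eta,\zeta)\big\rangle_n\le\frac{|K|+dM}{T_1-T_0}. \tag{12}
$$

**Part 4.** The quantities $Q_{l,x}(\eta,\zeta)$ and $Q_{l,x}(\beta,\zeta)$ differ by at most $4\Lambda$. They are equal when $\eta$ and $\beta$ agree at both $x$ and $x+1$. Since $[T_0,T_1]$ consists of whole periods, (11) and (12) give
$$
\sum_l|\gamma^L_l(k)-f_l(k_l)|\le\frac{|K|+dM}{T_1-T_0}+8\Lambda\sum_l\big\langle P(\eta\ne\beta\text{ on road }l)\big\rangle_n+O(1/n).
$$
Let $n\to\infty$ and apply Lemma 3.2. ∎

**Theorem 4.4 (Continuum limit at a junction).** *Assume (J). For every measurable $\rho^0$ with values in $[0,1]^d$, there is exactly one $\mathcal G$-solution $\rho$ with this initial datum. If $\eta^n$ has initial profile $\rho^0$, then, locally uniformly in probability,*
$$
N^n_l(t,x)\longrightarrow\int_0^tf_l(\rho_l(\tau,0+))\,d\tau-\int_0^x\rho_l(t,y)\,dy .
$$
*For arbitrary initial laws, the density of every limit point of $(N^n)$ is almost surely a $\mathcal G$-solution.*

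*Proof.* Let $N$ be a limit point. By Lemma 3.1 and (R3), its density is an entropy solution with a trace $u(t)$, which may be random. We must show that $\Delta(u(t))=0$ almost surely for almost every $t$.

Fix $\theta,\delta>0$ and $s\ge0$, and put $w=\theta\delta$ and $t=s+\delta$. Define
$$
Z_l(s)=\frac1w\int_0^w\rho_l(s,x)\,dx=\frac{N_l(s,0)-N_l(s,w)}{w}.
$$
Define $Z^n(s)$ in the same way from $N^n$. It depends only on the configuration at time $ns$.

Let $(\chi_k)$ be a finite continuous partition of unity on $[0,1]^d$, with $\chi_k$ supported within distance $\varepsilon$ of the point $k$. If $E\chi_k(Z(s))>0$, reweight the law of $\eta^n$ by $\chi_k(Z^n(s))$ and normalize.

This reweighting leaves the clocks after time $ns$ unchanged. The counts converge to the correspondingly reweighted law of $N$, for which the almost sure conclusions of Lemma 3.1 still hold. The proofs of Lemmas 3.2 and 4.3 use nothing else. Writing $\chi_k=\chi_k(Z(s))$, we obtain
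$$
E[\chi_k]\,\Delta(k)\le d\theta\,E[\chi_k]+8\Lambda\sum_lE[\chi_k]^{1/2}\big\langle E\,\chi_k(\rho_l-k_l)^2\big\rangle^{1/2}.
$$
Sum over $k$, apply the Cauchy–Schwarz inequality, and let $\varepsilon\to0$. Since $\Delta$ is continuous,
$$
E\Delta(Z(s))\le d\theta+8\Lambda\sum_l\big\langle E(\rho_l-Z_l(s))^2\big\rangle^{1/2}. \tag{13}
$$

Now let $\delta\to0$ with $\theta$ fixed. By (R3), $Z\to u$ in $L^1(0,T)$ almost surely. Moreover,
$$
\int_0^T\big\langle|\rho_l-Z_l(s)|\big\rangle\,ds
\le\frac1w\int_0^w\!\!\int_0^{T+\delta}|\rho_l(\tau,x)-u_l(\tau)|\,d\tau\,dx
+\sup_{0\le\sigma\le\delta}\int_0^T|u_l(s+\sigma)-u_l(s)|\,ds
+\int_0^T|u_l-Z_l|\,ds ,
$$
and all three terms tend to zero almost surely. All densities lie in $[0,1]$, so integrating (13) and using dominated convergence gives
$$
E\int_0^T\Delta(u(s))\,ds\le d\theta T .
$$
As $\theta$ is arbitrary, $\rho$ is almost surely a $\mathcal G$-solution.

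If the initial profile is $\rho^0$, Lemma 4.2 shows that all limit points have the same deterministic density. Lemma 3.1 and $N_l(0,0)=0$ then determine $N$ by the stated formula. Finally, every $\rho^0$ is the profile of some sequence of configurations, which proves existence. ∎

### 4.3. Convergence on a network

Consider finitely many junctions, each satisfying (J) with its own period. Each road is either semi-infinite or has $\lfloor n\ell\rfloor$ sites for some $\ell>0$ and joins two junctions. Seen from its other end, a road has $p_l$ and $q_l$ exchanged. Each junction has its own set $\mathcal G$, defined by (1) in isolation from the rest of the network.

**Corollary 4.5.** *Theorem 4.4 holds on every such network. The limit is the unique entropy solution whose traces at each junction belong to the set $\mathcal G$ of that junction.*

*Proof.* The proof of Lemma 3.1 applies whenever the interval used there avoids both ends of the road. Lemma 4.3 involves $\eta$ only on $K$ and on the first $M+1$ sites of the adjacent roads. It therefore applies at each junction when $w$ is less than half the shortest road length. The proof of Theorem 4.4 then gives the trace condition at every junction. In Lemma 4.2, group the boundary terms by junction and apply (9) to each group. ∎

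## 5. Stationary flows and the effective junction rule

Let $h(r)=r(1-r)$. The demand and supply of road $l$ are
$$
D_l(r)=|b_l|\,h\big(\min\{r,\tfrac12\}\big),\qquad S_l(r)=|b_l|\,h\big(\max\{r,\tfrac12\}\big).
$$
On an outgoing road, $g_l(r,k)=\min\{D_l(r),S_l(k)\}$. On an incoming road, $g_l(r,k)=-\min\{S_l(r),D_l(k)\}$.

**Theorem 5.1 (Limit of the stationary currents).** *For every $k\in[0,1]^d$, there is $\hat u\in\mathcal G$ such that*
$$
f_l(\hat u_l)=g_l(\hat u_l,k_l)\qquad\text{for all }l. \tag{14}
$$
*The limit $\Gamma(k)=\lim_{L\to\infty}\gamma^L(k)$ exists, and $\Gamma_l(k)=f_l(\hat u_l)$ for every such $\hat u$. Consequently:*

1. *$\Gamma$ is Lipschitz and depends only on the demands of the incoming roads and the supplies of the outgoing roads.*
2. *The junction condition of Theorem 4.4 reads $f_l(u_l(t))=\Gamma_l(u(t))$ for all $l$.*

*Proof.* By uniqueness and scale invariance, the $\mathcal G$-solution with constant datum $k$ depends only on $x/t$. Its trace is therefore a constant $\hat u\in\mathcal G$. Extending $\rho_l$ by $\hat u_l$ to $x<0$ gives the entropy solution of the Riemann problem $(\hat u_l,k_l)$ on the line. Its flux at $x=0$ is the Godunov flux, which proves (14).

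Now let $\hat u\in\mathcal G$ be any solution of (14). View the open junction of size $L=n$, in its periodic regime, as a network with roads of length 1. Each reservoir is a one-road junction with births and deaths. By (R4), its admissible traces form the set
$$
\mathcal B_l=\{r:f_l(r)=g_l(r,k_l)\},
$$
which contains $\hat u_l$. Since $g_l(\cdot,k_l)$ is nondecreasing,
$$
\Phi_l(r,\hat u_l)=|f_l(r)-f_l(\hat u_l)|\qquad\text{for }r\in\mathcal B_l .
$$

By Corollary 4.5, the density of every limit point almost surely has traces $u(t)\in\mathcal G$ at $x=0$ and $v_l(t)\in\mathcal B_l$ at $x=1$. Compare it with the constant $\hat u$ by Kruzhkov's inequality on $[0,T]\times[0,1]$. Using (9), we get
$$
\sum_l\int_0^T|f_l(v_l(t))-f_l(\hat u_l)|\,dt\le d+\int_0^T\sum_l\Phi_l(u_l(t),\hat u_l)\,dt\le d .
$$

For integer $T$, we have $E[N^L_l(T,1)-N^L_l(0,1)]=T\gamma_l^L(k)$. Along the subsequence defining the limit point, this converges to $E\int_0^Tf_l(v_l)\,dt$. Hence every limit point $\gamma$ of $\gamma^L(k)$ satisfies
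$$
\sum_l|\gamma_l-f_l(\hat u_l)|\le d/T .
$$
Letting $T\to\infty$ proves the convergence.

The Lipschitz bound follows from (7). Condition (14) involves $k$ only through demands and supplies, which completes statement 1. Statement 2 is then the definition (1). ∎

## 6. Application: symmetric merges and diverges

Let roads $1,\dots,m$ be incoming and road $0$ be outgoing, all totally asymmetric with jump rate 1. Take $K=\emptyset$. The only junction transitions are the jumps from $(i,1)$ to $(0,1)$, each at rate 1.

**Theorem 6.1.** *Let $D_i=D_i(k_i)$ and $S=S_0(k_0)$. The limiting flow $\phi_i=-\Gamma_i(k)$ from road $i$ is*
$$
\phi_i=\min\{D_i,\lambda\},\qquad\text{where}\quad\sum_{i=1}^m\min\{D_i,\lambda\}=\min\Big\{\sum_{i=1}^mD_i,\ S\Big\}.
$$

*Proof.* Take $\hat u$ from Theorem 5.1. Then $\phi_i=h(\hat u_i)$, and conservation of particles gives $\phi_0:=h(\hat u_0)=\sum_{i\ge1}\phi_i$. By (14):

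- $\phi_i\le D_i$, with equality if $\hat u_i\le\frac12$;
- $\phi_0\le S$, with equality if $\hat u_0\ge\frac12$.

If $\phi_i=D_i$ for all $i\ge1$, the formula holds. Otherwise fix any $i$ with $\phi_i<D_i$, so that $\hat u_i>\frac12$.

Let $e_i=e_0=\frac12$, and let $e_j=0$ on the other roads. In the open junction with densities $e$, those other roads can be taken empty. Roads $i$ and $0$ then form a homogeneous segment in Bernoulli equilibrium, so $e\in\mathcal G$.

Suppose that $\hat u_0<\frac12$. Applying (9) to $\hat u$ and $e$ gives
$$
\Big(\tfrac14-\phi_i\Big)-\sum_{j\ne0,i}\phi_j+\Big(\tfrac14-\phi_0\Big)=\tfrac12-2\phi_0\le0 .
$$
This contradicts $\phi_0=h(\hat u_0)<\frac14$. Hence $\hat u_0\ge\frac12$ and $\phi_0=S$.

The set $\mathcal G$ is invariant under the exchange of two incoming roads $i$ and $j$. Applying (9) to $\hat u$ and its image shows that $\hat u_j<\hat u_i$ implies $\phi_j\le\phi_i$. If instead $\hat u_j\ge\hat u_i>\frac12$, then $\phi_j\le\phi_i$ because $h$ decreases on $[\frac12,1]$.

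Thus every road with $\phi_i<D_i$ carries the largest flow $\lambda=\max_{j\ge1}\phi_j$. It follows that $\phi_j=\min\{D_j,\lambda\}$ for all $j\ge1$, and these flows sum to $S$. ∎

Exchanging particles and holes gives the corresponding rule for one road feeding $m$ roads at rate 1 each, with demands and supplies interchanged.

For $m=2$, Theorem 6.1 is Daganzo's merge with equal priorities. With entry rate $\alpha\in[0,1]$ on both incoming roads and exit rate $\alpha'\in[0,1]$, the total stationary current tends to
$$
\min\big\{2h(\min\{\alpha,\tfrac12\}),\ h(\min\{\alpha',\tfrac12\})\big\}.
$$
For $\alpha'\ge\frac12$, it saturates at $\alpha=\frac12-\frac1{\sqrt8}$, as predicted by Pronina and Kolomeisky (2005).

When two full roads discharge into an empty one, each carries the flow $\frac18$. The macroscopic density just upstream of the junction is $\frac12+\frac1{\sqrt8}$. This is the situation studied by Zhang et al. (2019).

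## 7. Concluding remarks

The asymmetric exclusion process on a finite network converges to a well-posed LWR network model. The layout of a junction, its signal plan and its microscopic correlations enter the limit only through the map $\Gamma$. This map can be obtained from the junction alone, by attaching reservoirs and letting their distance grow.

Three questions are not settled here.

- The proof gives no rate of convergence, because Lemma 3.2 uses compactness.
- Outside special cases such as Section 6, $\Gamma$ is characterized as a limit and not by a closed formula. The capacity of a single slow bond is already a special case of that problem.
- Particles carry no destinations. Prescribed routes destroy the order preservation behind (6) and would need another argument.
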